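\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[hidelinks,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb R}
\newcommand{\gFS}{g_{\mathrm{FS}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\HSC}{HSC}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[On the sharp isoperimetric constant of K\"ahler manifolds]{On the sharp isoperimetric constant of positively curved K\"ahler manifolds}
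\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a compact connected K\"ahler manifold whose holomorphic sectional
curvature is at least $2$, or whose Ricci curvature is at least $2$. We prove
that the Cheeger isoperimetric constant of $M$ is at least $\sqrt2$. Under
either hypothesis the bound is optimal in every dimension. Equality
characterizes the projective line in the first case, and products with a
projective line in the second. As a consequence, every closed embedded minimal
hypersurface of $M$ has area at least $\Vol(M)/\sqrt2$.
\end{abstract}
\maketitle

\section{Introduction}

We normalize the Fubini--Study metric $\gFS$ so that its holomorphic sectional
curvature is $2$. The Cheeger isoperimetric constant of a compact manifold is
$$
 h(M)=\inf_\Omega\frac{\Area(\partial\Omega)}
 {\min\{\Vol(\Omega),\Vol(M\setminus\Omega)\}},
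$$
where $\Omega$ runs over the nonempty proper open subsets with smooth boundary.
For $(\CP^1,\gFS)$ the infimum is attained by a hemisphere and equals $\sqrt2$.

Under a positive lower Ricci bound, Riemannian comparison geometry gives sharp
estimates for the diameter, the volume, the first eigenvalue and the
isoperimetric constant. For a K\"ahler manifold $(M^n,g,J)$ with holomorphic
sectional curvature $\HSC\geq2$, the first three now have sharp counterparts.
The diameter is at most $\pi/\sqrt2$ by Tsukamoto~\cite{Tsukamoto}, and
rigidity theorems for this bound were obtained by Chu, Lee, and
Zhu~\cite{CLZ} and by Zhu~\cite{Zhu}. Datar and Seshadri~\cite{DS} showed that
the volume is at most that of $\CP^n$. Improving an estimate of Wang and
Yang~\cite{WY}, Fan, Wang, and Yang~\cite[Theorem~1.1]{FWY} proved that the
first positive eigenvalue of the Laplace--Beltrami operator satisfies
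\begin{equation}\label{eq:gap}
 \lambda_1\geq4,
\end{equation}
with equality only for $(\CP^1,\gFS)$. We know of no sharp isoperimetric
inequality under $\HSC\geq2$ when $n\geq2$.

The sharp isoperimetric constant has also been missing for K\"ahler manifolds
with $\Ric\geq2g$. Here the optimal volume bound is due to Zhang~\cite{Zhang},
and \eqref{eq:gap} is a classical theorem of Lichnerowicz~\cite{Lich}. Both are
stronger than their Riemannian versions. This leads to the following question.

\begin{question}\label{q:main}
Let $(M^n,g,J)$ be a compact connected K\"ahler manifold with $\HSC\geq2$, or
with $\Ric\geq2g$. What is the optimal lower bound for $h(M)$, and when is it
attained?
\end{question}

Under $\Ric\geq2g$, the L\'evy--Gromov inequality~\cite{Gromov} gives a lower
bound which equals $\sqrt{3/2}$ for $n=2$ and tends to $2/\sqrt\pi$ as
$n\to\infty$. Combining \eqref{eq:gap} with the form of Buser's inequality due
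to De~Ponti and Mondino~\cite{DM} gives a bound of about $1.28$. Neither
argument applies under $\HSC\geq2$, which allows negative Ricci curvature.
K\"ahler improvements of the Sobolev inequalities were found by Baudoin and
Munteanu~\cite{BM} and by Chakraborty, Wang, and Wu~\cite{CWW}. The Cheeger
constant of a product of equal round spheres follows from the work of Barthe
and Maurey~\cite{BaM}. We answer Question~\ref{q:main} under both hypotheses.

\begin{theorem}\label{thm:main}
Let $(M^n,g,J)$ be a compact connected K\"ahler manifold with $\HSC\geq2$ or
with $\Ric\geq2g$. Then
$$
 h(M)\geq\sqrt2,
$$
and under either hypothesis the constant is optimal for every $n\geq1$.
Moreover:
\begin{enumerate}
\item If $\HSC\geq2$, equality holds exactly when $M$ is biholomorphically
isometric to $(\CP^1,\gFS)$.
\item If $\Ric\geq2g$, equality holds exactly when $M$ is biholomorphically
isometric to a product $(\CP^1,\gFS)\times N$, where $N$ is a point or a compact
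K\"ahler manifold with $\Ric_N\geq2g_N$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:minimal}
Under either hypothesis of Theorem~\ref{thm:main}, every closed embedded minimal
real hypersurface $\Sigma\subset M$ satisfies
$$
 \Area(\Sigma)\geq\Vol(M)/\sqrt2.
$$
\end{corollary}

The theorem gives the optimal perimeter bound for sets of half the total volume.
We do not determine the optimal bound at other volume fractions.

The proof deforms the perimeter into the Poincar\'e inequality. We use a family
of functionals $\cF_r$, $0<r\leq1$, of Modica--Mortola type~\cite{MM}. Their
minimum $e(r)$ is bounded above by the isoperimetric deficit as $r\to0$. A
weighted Bochner inequality for the minimizers shows that $e$ is nonincreasing.
The same inequality with other weights bounds $e(1)$ below by the deficit in the
Poincar\'e inequality, which is nonnegative by \eqref{eq:gap}. This settles the
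case of half volume, and a second variation argument reduces the theorem to that
case. The idea of reaching a sharp isoperimetric inequality through the Bochner
formula along a deformation goes back to Bakry and Ledoux~\cite{BL}, who used a
diffusion semigroup. Weighting the two parts of the complex Hessian separately
is an idea used in \cite{BM,CWW}, and a Bochner formula for holomorphic sectional
curvature underlies \cite{WY}.

\section*{Declaration of AI usage}
The arguments and the text of this paper were produced by an AI model.

\section{Proof of the main theorem}

We replace $g$ by $2g$. The assumption becomes
$$
 \HSC\geq1\quad\text{or}\quad\Ric\geq g,
$$
and the goal becomes $h(M)\geq1$. Volumes $|\Omega|$, perimeters $P(\Omega)$ and
all integrals are divided by $\Vol(M)$, so that $|M|=1$. In both cases
\eqref{eq:gap} reads
\begin{equation}\label{eq:poincare}
 \int_M|\nabla f|^2\geq2\Var(f),\qquad
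 \Var(f)=\int_Mf^2-\Bigl(\int_Mf\Bigr)^2.
\end{equation}
For a function $f$ we write $G=|\nabla f|^2$. The first lemma puts the two
curvature assumptions into a common form.

\begin{lemma}\label{lem:fields}
Let $f$ be smooth on an open subset of $M$. There are locally Lipschitz vector
fields $X,Y$, vanishing on $\{G=0\}$, and functions $p,q$ on $\{G>0\}$ with
$|p|+|q|\leq C(n)|\nabla^2f|$, such that on $\{G>0\}$ we have
$$
 \langle X,\nabla f\rangle=-pG,\quad
 \langle Y,\nabla f\rangle=-qG,\quad
 \langle\nabla G,\nabla f\rangle=2G(\Delta f-p-q),
$$
and, for all real numbers $0\leq\alpha\leq3\beta$,
\begin{equation}\label{eq:fields}
 \alpha\dv X+\beta\dv Y\geq\alpha(G+2p^2-2p\Delta f)
 +\bigl(\tfrac43\beta+\tfrac29\alpha\bigr)q^2-2\beta q\Delta f.
\end{equation}
\end{lemma}

\begin{proof}
Put $T=\nabla f$ and regard $A=\nabla^2f$ as an endomorphism. Where $T\neq0$,
put $\nu=T/|T|$ and $\xi=J\nu$, and write
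$$
 A\nu=b\nu+c\xi+z,\qquad A\xi=c\nu+a\xi+w,\qquad\eta=\Delta f-a-b,
$$
with $z$ and $w$ orthogonal to $\nu$ and $\xi$. Then
$\langle\nabla G,T\rangle=2bG$, so the third identity will hold as soon as
$p+q=a+\eta$.

Every vector field $V$ satisfies
\begin{equation}\label{eq:bochner}
 \dv\bigl(\nabla_VV-(\dv V)V\bigr)=\tr\bigl((\nabla V)^2\bigr)-(\dv V)^2+\Ric(V,V).
\end{equation}
We apply this to $T$ and to $JT$, noting that $\nabla(JT)=JA$ has trace zero.
For $X_\pm=AT-(\Delta f)T\pm JAJT$ we obtain
\begin{equation}\label{eq:pm}
 \begin{aligned}
 \dv X_+&=\tfrac12|A+JAJ|^2-(\Delta f)^2+2\Ric(T,T),\\
 \dv X_-&=\tfrac12|A-JAJ|^2-(\Delta f)^2.
 \end{aligned}
\end{equation}
Also $\langle X_+,T\rangle=-(2a+\eta)G$ and $\langle X_-,T\rangle=-\eta G$. The
symmetric operator $A-JAJ$ commutes with $J$ and sends $\nu$ to
$(a+b)\nu+z-Jw$. Hence
\begin{equation}\label{eq:minus}
 \dv X_-\geq\eta^2-2\eta\Delta f+2|z-Jw|^2.
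\end{equation}

Suppose first that $\Ric\geq g$. Take
$$
 X=\tfrac12X_+,\quad Y=\tfrac12X_-,\quad p=a+\tfrac12\eta,\quad q=\tfrac12\eta.
$$
The diagonal entries of $A+JAJ$ at $\nu$ and $\xi$ are $\pm(\Delta f-2p)$, so
$\dv X\geq G+2p^2-2p\Delta f$. By \eqref{eq:minus} we have
$\dv Y\geq2q^2-2q\Delta f$. Since $2\beta\geq\frac43\beta+\frac29\alpha$, this
proves \eqref{eq:fields}.

Suppose next that $\HSC\geq1$, and set
$$
 W=\langle AT,JT\rangle JT-\langle AJT,JT\rangle T=G^{3/2}(c\xi-a\nu).
$$
The third derivatives of $f$ enter $\dv W$ only through
$$
 \langle(\nabla_{JT}A)T-(\nabla_TA)JT,JT\rangle=\langle R(JT,T)T,JT\rangle\geq G^2.
$$
Computing the other terms from $\nabla T=A$ and $\nabla(JT)=JA$ gives
$$
 \dv W\geq G\bigl(G+|A\xi|^2+3\langle A\nu,JA\xi\rangle-a\Delta f\bigr).
$$
The field $X_0=W/G$ is homogeneous of degree one in $T$, so its extension by
zero to $\{G=0\}$ is locally Lipschitz. We have
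$$
 \langle A\nu,JA\xi\rangle=c^2-ab+\langle z,Jw\rangle
 \quad\text{and}\quad\langle W,\nabla G\rangle=2G^2(c^2-ab).
$$
Substituting $b=\Delta f-a-\eta$ and dropping $2c^2$, we find
$$
 \dv X_0\geq G+2a^2+a\eta-2a\Delta f+|w|^2+3\langle z,Jw\rangle.
$$
The last two terms equal $4|w|^2+3\langle z-Jw,Jw\rangle$, which is at least
$-\frac9{16}|z-Jw|^2$. Now take
$$
 X=X_0+\tfrac14X_-,\quad Y=\tfrac34X_-,\quad p=a+\tfrac14\eta,\quad q=\tfrac34\eta.
$$
With \eqref{eq:minus} we obtain
\begin{align*}
 \dv X&\geq G+2p^2-2p\Delta f+\tfrac29q^2-\tfrac1{16}|z-Jw|^2,\\
 \dv Y&\geq\tfrac43q^2-2q\Delta f+\tfrac32|z-Jw|^2,
\end{align*}
and \eqref{eq:fields} follows because $\alpha\leq3\beta$.
\end{proof}

We now define the functionals. Put $\phi(t)=1-t^2$. A function of $t$ appearing
in an expression on $M$ is always evaluated at $t=f$. For a $C^2$ function
$\psi(t)$, set
$$
 \cE_\psi(f)=\int_M\Bigl(\tfrac12\psi''\,(G+\phi)-f\psi'+\psi\Bigr).
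$$
This expression is linear in $\psi$, and
\begin{equation}\label{eq:quadratic}
 \cE_{(t^2-1)/2}(f)=\int_M\bigl(\tfrac12G-f^2\bigr).
\end{equation}
Let $\Psi$ be the even $C^3$ function with $\Psi(t)=|t|$ for $|t|\geq1$ and
$\Psi''(t)=\frac{15}8(1-t^2)^2$ for $|t|\leq1$. For $0<r\leq1$, put
$$
 \psi_r(t)=r\Psi(t/r)-1,\qquad s(t)=r^2-t^2,\qquad\kappa_r=\frac{1+2r}8.
$$
On $[-r,r]$ we have $\psi_r''=c_rs^2$, where $c_r=15/(8r^5)$. Define
$$
 \cF_r(f)=\cE_{\psi_r}(f)+\frac1{2\kappa_r}\Bigl(\int_M\psi_r'\Bigr)^2
 \quad\text{and}\quad e(r)=\inf_f\cF_r(f).
$$
The infimum is over all $f:M\to[-r,r]$ such that
$$
 u=r^2f-\tfrac13f^3
$$
belongs to $H^1(M)$, and the term $\psi_r''G$ is read as $c_r|\nabla u|^2$. Every
Lipschitz function with $|f|\leq r$ is admissible. Finally, we write
$$
 \delta=G-\phi\quad\text{and}\quad E=\Delta f+2f.
$$
Both quantities vanish for a height function on the unit two-sphere.

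\begin{lemma}\label{lem:minimizer}
The function $e$ is continuous on $(0,1]$. For each $r$, the infimum is attained
by a Lipschitz function $f$ which is smooth on $U=\{|f|<r\}$. On $U$ it satisfies
\begin{equation}\label{eq:EL}
 E=m+\frac{2f}s\,\delta,\qquad\text{where}\quad m=\frac1{\kappa_r}\int_M\psi_r'.
\end{equation}
Moreover, $u\in W^{2,2}(M)$, and there is a constant $C$ such that on $U$
\begin{equation}\label{eq:bounds}
 G\leq C\phi\quad\text{and}\quad s|\nabla^2f|\leq|\nabla^2u|+C.
\end{equation}
\end{lemma}

\begin{proof}
Under the substitution $f=r\hat f$, the admissible class becomes independent of
$r$. The gradient term becomes $r$ times a fixed nonnegative functional of
$\hat f$. On compact subsets of $(0,1]$, the other terms are bounded and are
continuous in $r$ uniformly in $\hat f$. Thus $e$ is continuous.

Fix $r$ and use $u$ as the unknown, subject to $|u|\leq2r^3/3$. Since $du/df=s$,
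we have
$$
 \frac d{du}\bigl(\tfrac12\psi_r''\phi-f\psi_r'+\psi_r\bigr)=c_r(s\phi)'
 \quad\text{and}\quad\frac d{du}\psi_r'=c_rs.
$$
Both derivatives are bounded. So $\cF_r$ is the sum of
$\frac{c_r}2\int_M|\nabla u|^2$ and a functional which is Lipschitz in the $L^1$
norm of $u$, and a minimizer exists by the direct method.

For a smooth function $\zeta$, compare $u$ with the truncation of
$u+\varepsilon\zeta$ at $\pm2r^3/3$. Truncation does not increase the Dirichlet
energy, and the result differs from $u$ by at most $|\varepsilon\zeta|$. Letting
$\varepsilon\to0$ from both sides gives
$|\int_M\langle\nabla u,\nabla\zeta\rangle|\leq C\int_M|\zeta|$. Hence
$\Delta u$ is bounded and $u\in W^{2,2}\cap C^1$. In particular, $U$ is open and
$\Delta u=0$ almost everywhere outside $U$. On $U$ the Euler--Lagrange equation is
$$
 \Delta u=(s\phi)'+ms=-2f(\phi+s)+ms.
$$
It shows that $f$ is smooth on $U$. Since $\Delta u=s\Delta f-2fG$, it is
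equivalent to \eqref{eq:EL}. As $s\leq\phi$, it also gives $|\Delta u|\leq C\phi$
almost everywhere on $M$.

To prove the gradient bound, fix $x_0\in U$. By symmetry we may assume
$f(x_0)\geq0$. Put $\sigma=s(f(x_0))$ and
$$
 v=\tfrac23r^3-u+\sigma^2=\tfrac13(r-f)^2(2r+f)+\sigma^2.
$$
Then $v\geq\sigma^2$ on $M$ and $v(x_0)\leq C\sigma^2$. If $r<1$, let
$\varrho=\sigma$. If $r=1$, let $\varrho=\sqrt\sigma$ and note that
$\phi\leq C\sqrt v\leq Cv/\sigma$. In both cases
$|\Delta v|\leq C\varrho^{-2}v$, with $C$ independent of $x_0$. The Harnack
inequality and the interior gradient estimate, on a ball about $x_0$ of radius
comparable to $\varrho$, give
$$
 \sigma\sqrt{G(x_0)}=|\nabla v(x_0)|\leq C\varrho^{-1}v(x_0)\leq C\varrho^{-1}\sigma^2.
$$
Thus $G\leq C$ if $r<1$, and $G\leq C\phi$ if $r=1$. Since $\phi\geq1-r^2$, the
first bound in \eqref{eq:bounds} holds in both cases. It follows that the
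continuous function $f$ is Lipschitz on $M$. The second bound comes from
$\nabla^2u=s\nabla^2f-2f\,df\otimes df$.
\end{proof}

The next lemma is the weighted Bochner inequality.

\begin{lemma}\label{lem:weighted}
Let $f$ be a minimizer as in Lemma~\ref{lem:minimizer}. Let $\alpha$ and $\beta$
be smooth functions on $[-r,r]$, positive in the interior, such that
\begin{equation}\label{eq:weights}
 \tfrac13\alpha\leq\beta\leq\alpha\quad\text{and}\quad(\beta\phi^2)'=\alpha'\phi^2.
\end{equation}
Put $\mu=\alpha\phi$, and assume that $\mu$, $\mu'$ and $\phi\mu''$ vanish at
$\pm r$. Then
$$
 \cE_\mu(f)\leq-\int_U\cQ\quad\text{and}\quad\int_M\mu'=-\int_U\cL,
$$
where $\cL=\alpha'\delta+\alpha E$ and
$$
 \cQ=-\tfrac12\alpha E^2-\tfrac32\alpha'\delta E-\tfrac12\alpha''\delta^2
 -\omega\Bigl(E+\frac{2f}\phi\delta\Bigr)^2,\qquad
 \omega=\frac{9\beta^2}{12\beta+2\alpha}.
$$
\end{lemma}

\begin{proof}
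Let $X,Y,p,q$ be given by Lemma~\ref{lem:fields} on $U$, and set
$$
 Z=\alpha X+\beta Y+\bigl(\chi-\tfrac12\alpha'G\bigr)\nabla f,
 \qquad\chi(t)=\tfrac32\alpha'\phi-2t\alpha.
$$
Where $G>0$, we have
$$
 \dv\bigl(-\tfrac12\alpha'G\nabla f\bigr)
 =-\tfrac12\alpha''G^2-\tfrac32\alpha'G\Delta f+\alpha'G(p+q).
$$
Differentiating the weights in $\alpha X+\beta Y$ contributes
$-\alpha'pG-\beta'qG$. By \eqref{eq:weights} we have
$\alpha'-\beta'=-4t\beta/\phi$. So, after we apply \eqref{eq:fields}, the terms
containing $p$ are
$$
 \alpha(2p^2-2p\Delta f)\geq-\tfrac12\alpha(\Delta f)^2,
$$
and those containing $q$ are
$$
 \bigl(\tfrac43\beta+\tfrac29\alpha\bigr)q^2
 -2\beta q\Bigl(\Delta f+\frac{2f}\phi G\Bigr)
 \geq-\omega\Bigl(\Delta f+\frac{2f}\phi G\Bigr)^2.
$$
Since $\Delta f+2fG/\phi=E+2f\delta/\phi$, we obtain
\begin{equation}\label{eq:divZ}
 \dv Z\geq B(G,\Delta f)-\omega\Bigl(E+\frac{2f}\phi\delta\Bigr)^2,
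\end{equation}
where
$$
 B(G,D)=(\alpha+\chi')G+\chi D-\tfrac12\alpha D^2-\tfrac32\alpha'GD-\tfrac12\alpha''G^2.
$$
At almost every point of $\{G=0\}\cap U$, both $\nabla^2f$ and $\nabla Z$ vanish,
so both sides of \eqref{eq:divZ} are zero. Hence \eqref{eq:divZ} holds almost
everywhere on $U$.

We have $\chi'=\frac32\alpha''\phi-5t\alpha'-2\alpha$ and
$\mu''=\alpha''\phi-4t\alpha'-2\alpha$. At $(G,D)=(\phi,-2f)$, these give
$$
 B=\mu''\phi-f\mu'+\mu,\qquad\partial_GB=\tfrac12\mu'',\qquad\partial_DB=0.
$$
Expanding the quadratic polynomial $B$ about this point turns \eqref{eq:divZ} into
\begin{equation}\label{eq:divZ2}
 \dv Z\geq\tfrac12\mu''(G+\phi)-f\mu'+\mu+\cQ.
\end{equation}
We also have the identity
\begin{equation}\label{eq:div-alpha}
 \dv(\alpha\nabla f)=\mu'+\cL.
\end{equation}

It remains to integrate over $U$. The vanishing of $\mu$ and $\mu'$ at $\pm r$
implies $\phi\alpha\leq Cs^2$ and $\phi|\alpha'|\leq Cs$, both for $r<1$ and for
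$r=1$. By \eqref{eq:EL} and \eqref{eq:bounds}, we have $|\delta|\leq C\phi$ and
$|E|\leq C\phi/s$. Thus the right sides of \eqref{eq:divZ2} and
\eqref{eq:div-alpha} are bounded, and
$$
 |\langle Z,\nabla f\rangle|+\alpha G
 \leq C\phi\bigl(\alpha|\nabla^2f|+|\alpha'|+\alpha\bigr)
 \leq Cs\bigl(1+|\nabla^2u|\bigr).
$$
Multiply \eqref{eq:divZ2} and \eqref{eq:div-alpha} by $\theta(s/\varepsilon)$,
where $\theta$ is a smooth nondecreasing function equal to $0$ on $(-\infty,1]$
and to $1$ on $[2,\infty)$. After integration by parts, the left sides are
bounded in absolute value by
$$
 C\int_{\{0<s<2\varepsilon\}}\bigl(1+|\nabla^2u|\bigr),
$$
which tends to zero with $\varepsilon$. Outside $U$ we have $G=0$ almost
everywhere, so $\mu'$ and the integrand of $\cE_\mu$ vanish almost everywhere
there. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:monotone}
The function $e$ is nonincreasing on $(0,1]$.
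\end{lemma}

\begin{proof}
Fix $r<1$ and a minimizer $f$ of $\cF_r$. Since $f$ is Lipschitz, it is
admissible for every larger value of the parameter. On $[-r,r]$ we have
$$
 \mu:=\partial_r\psi_r=\frac5{16}\Bigl(1-\frac{t^2}{r^2}\Bigr)^3=\frac{5s^3}{16r^6}.
$$
Put $\rho=s/\phi\in[0,1]$, $\alpha=\mu/\phi$ and $\beta=(1-\rho/2)\alpha$. Since
$s'=\phi'$, we have
$$
 \bigl(s^3\phi-\tfrac12s^4\bigr)'=(3s^2\phi-s^3)s'=(s^3/\phi)'\phi^2.
$$
So \eqref{eq:weights} holds, and Lemma~\ref{lem:weighted} applies. As
$\partial_r\kappa_r=1/4$, the upper right derivative of $e$ at $r$ is at most
\begin{equation}\label{eq:derivative}
 \partial_r\cF_r(f)=\cE_\mu(f)+m\int_M\mu'-\frac{m^2}8
 \leq-\int_U(\cQ+m\cL)-\frac{m^2}8.
\end{equation}

Put $x=2f\delta/s$. Equation \eqref{eq:EL} gives $E=m+x$ and
$E+2f\delta/\phi=m+(1+\rho)x$. Differentiating $\alpha$ gives
$$
 \alpha'\delta=-(3-\rho)\alpha x\quad\text{and}\quad
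 \alpha''\delta^2=(6-6\rho+2\rho^2)\alpha x^2-\frac{2(3-\rho)}s\alpha\delta^2.
$$
Also $\omega\leq\frac23\beta=\frac13(2-\rho)\alpha$, because $\beta\leq\alpha$.
Therefore
\begin{align*}
 \frac{\cQ+m\cL}\alpha
 &\geq-\tfrac12(m+x)^2+\tfrac32(3-\rho)x(m+x)-(3-3\rho+\rho^2)x^2\\
 &\qquad-\tfrac13(2-\rho)\bigl(m+(1+\rho)x\bigr)^2+m^2-(2-\rho)mx\\
 &=\tfrac16\Bigl((2\rho-1)m^2+(1-7\rho+4\rho^2)mx
   +(2-\rho)(1+2\rho-2\rho^2)x^2\Bigr).
\end{align*}
For $0\leq\rho\leq1$ we have
$$
 |1-7\rho+4\rho^2|\leq\tfrac{33}{16}<\sqrt5
 \quad\text{and}\quad(2-\rho)(1+2\rho-2\rho^2)\geq1.
$$
Minimizing in $x$ and using $\alpha\leq5/16$, we get
$$
 \cQ+m\cL\geq-\tfrac38\alpha m^2\geq-\tfrac18m^2.
$$
Hence the right side of \eqref{eq:derivative} is nonpositive. Since $e$ is
continuous, it is nonincreasing.
\end{proof}

\begin{lemma}\label{lem:endpoint}
Let $f$ be a minimizer of $\cF_1$. Then
$$
 e(1)\geq\Bigl(\frac12\int_MG-\Var(f)\Bigr)+\frac18\int_M\delta^2+\frac3{512}m^2\geq0.
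$$
If $e(1)=0$, then $f$ is smooth on $M$, $\Delta f=-2f$ and $|\nabla f|^2=1-f^2$.
\end{lemma}

\begin{proof}
Now $s=\phi$. Put $k=2\phi+\phi^2\in[0,3]$, and take
$$
 \alpha=\frac k{16},\qquad\beta=\frac1{16}\Bigl(\frac23\phi+\frac12\phi^2\Bigr),
 \qquad\mu=\alpha\phi.
$$
These functions satisfy the assumptions of Lemma~\ref{lem:weighted}. We have
$\mu''=1-\frac{15}8\phi^2$, and a comparison of values and first derivatives at
$t=1$ gives
$$
 \psi_1+\mu=\tfrac12(t^2-1)\quad\text{on }[-1,1].
$$
Extend $\cQ$ and $\cL$ by zero outside $U$. Since $\kappa_1=3/8$,
Lemma~\ref{lem:weighted} and \eqref{eq:quadratic} give
\begin{equation}\label{eq:mean}
 e(1)\geq\int_M\bigl(\tfrac12G-f^2+\cQ\bigr)+\tfrac3{16}m^2
 \quad\text{and}\quad\int_Mf=\int_M\bigl(\tfrac38m-\cL\bigr).
\end{equation}
By the Cauchy--Schwarz inequality,
$$
 e(1)\geq\frac12\int_MG-\Var(f)+\int_M\mathcal R,\qquad
 \mathcal R=\cQ+\tfrac3{16}m^2-\bigl(\tfrac38m-\cL\bigr)^2.
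$$
Outside $U$ we have $\mathcal R=\frac3{64}m^2$, and $\delta=0$ almost everywhere.

On $U$, put $x=2f\delta/\phi$. Then $E=m+x$ and $E+2f\delta/\phi=m+2x$. Moreover,
$$
 16\alpha'\delta=-2(\phi+\phi^2)x,\qquad
 16\alpha''\delta^2=2\phi^2x^2-4(1+\phi)\delta^2,
$$
and
$$
 16\omega=\frac{\phi(4+3\phi)^2}{16(3+2\phi)}\leq\frac{\phi+\phi^2}3,\qquad
 16\bigl(\tfrac38m-\cL\bigr)=(6-k)m+\phi^2x.
$$
Substitution gives $16\mathcal R\geq2\delta^2+a_0m^2+a_1mx+a_2x^2$, where
\begin{align*}
 a_0&=3-\tfrac43\phi-\tfrac56\phi^2-\tfrac1{16}(6-k)^2
     =\tfrac34+\tfrac16\phi-\tfrac1{12}\phi^2-\tfrac1{16}k^2,\\
 a_1&=-\tfrac13\phi+\tfrac23\phi^2-\tfrac18(6-k)\phi^2
     =\phi\bigl(-\tfrac13-\tfrac1{12}\phi+\tfrac18k\phi\bigr),\\
 a_2&=\tfrac23\phi+\tfrac16\phi^2-\tfrac1{16}\phi^4.
\end{align*}
Since $0<\phi\leq1$, we have $a_0\geq\frac3{16}$, $|a_1|\leq\frac12\phi$ and
$a_2\geq\frac23\phi$. Minimizing in $x$ gives
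$16\mathcal R\geq2\delta^2+\frac3{32}m^2$. This proves the first inequality, and
the second follows from \eqref{eq:poincare}.

If $e(1)=0$, then $m=0$ and $\delta=0$ almost everywhere. So $\cL=0$, and $f$ has
mean zero by \eqref{eq:mean}. Equality holds in \eqref{eq:poincare}, and hence
$\Delta f=-2f$ on $M$.
\end{proof}

These lemmas will handle sets of half volume. To treat the other volumes, we
show that hypersurfaces of small constant mean curvature are unstable.

\begin{lemma}\label{lem:unstable}
Let $\Sigma\subset M$ be a nonempty smooth hypersurface of finite area, with unit
normal $\nu$, shape operator $S$ and constant mean curvature $H=\tr S\in[-1,1]$.
Suppose that there are $\zeta_j\in C_c^\infty(\Sigma)$ with $\zeta_j\to1$ in
$L^2$ and $\int_\Sigma|\nabla\zeta_j|^2\to0$. Then, for large $j$,
$$
 \int_\Sigma|\nabla\zeta_j|^2<\int_\Sigma\bigl(\Ric(\nu,\nu)+|S|^2\bigr)\zeta_j^2.
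$$
\end{lemma}

\begin{proof}
This is clear if $\Ric\geq g$, so assume $\HSC\geq1$. The field $\xi=J\nu$ is
tangent to $\Sigma$. Write $S\xi=a\xi+w$ with $w\perp\xi$, and let $S_0$ be the
compression of $S$ to $T\Sigma\cap\xi^\perp$. Since $\nabla^\Sigma_V\xi$ is the
tangential part of $JSV$, we have
$$
 \dv_\Sigma\xi=0,\qquad\nabla^\Sigma_\xi\xi=Jw,\qquad
 \tr\bigl((\nabla^\Sigma\xi)^2\bigr)=\tr(JS_0JS_0)\leq|S_0|^2.
$$
The Gauss equation and the $J$-invariance of the Ricci tensor give
$$
 \Ric_\Sigma(\xi,\xi)=\Ric(\nu,\nu)-\HSC(\nu)+aH-a^2-|w|^2.
$$
Apply \eqref{eq:bochner} on $\Sigma$ to $\xi$, and use
$|S|^2=a^2+2|w|^2+|S_0|^2$. The result is
\begin{align*}
 \Ric(\nu,\nu)+|S|^2&\geq1+2a^2-aH+3|w|^2+\dv_\Sigma(Jw)\\
 &\geq\tfrac78+3|w|^2+\dv_\Sigma(Jw).
\end{align*}
Multiplying by $\zeta_j^2$ and integrating by parts, we get
$$
 \int_\Sigma\bigl(\Ric(\nu,\nu)+|S|^2\bigr)\zeta_j^2
 \geq\frac78\int_\Sigma\zeta_j^2-\int_\Sigma|\nabla\zeta_j|^2,
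$$
and the lemma follows.
\end{proof}

We combine this with two standard facts. Suppose that a set $\Omega$ of finite
perimeter, with $0<|\Omega|<1$, minimizes $P-H|\cdot|$ under perturbations of
small volume in a neighborhood of its boundary. First, its boundary consists of a
smooth hypersurface $\Sigma$ of mean curvature $H$ and a closed singular set of
Hausdorff dimension at most $2n-8$; see \cite{Morgan}. Second, $\Sigma$ carries
functions $\zeta_j$ as in Lemma~\ref{lem:unstable}; see \cite[Lemma~3.1]{MR}. The
second variation of $P-H|\cdot|$ is nonnegative on $C_c^\infty(\Sigma)$.
Therefore Lemma~\ref{lem:unstable} shows that
\begin{equation}\label{eq:no-minimizer}
 \text{no such local minimizer exists when }|H|\leq1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega$ have smooth boundary, and let $f_r$ be the signed distance to
$\partial\Omega$, negative in $\Omega$ and truncated at $\pm r$. We have
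$\int_\R\psi_r''\,dt=2$, and $\psi_r-t\psi_r'\to-1$ uniformly as $r\to0$. The
coarea formula gives
$$
 \lim_{r\to0}\cF_r(f_r)=2P(\Omega)-1+4(1-2|\Omega|)^2.
$$
By Lemmas~\ref{lem:monotone} and~\ref{lem:endpoint}, it follows that
\begin{equation}\label{eq:half}
 2P(\Omega)-1+4(1-2|\Omega|)^2\geq e(1)\geq0.
\end{equation}
By approximation, \eqref{eq:half} holds for every set of finite perimeter.

Suppose that $h=h(M)\leq1$. The ratio $P(\Omega)/|\Omega|$ tends to infinity as
$|\Omega|\to0$. So compactness in $BV$ gives a set $\Omega$ with
$0<|\Omega|\leq1/2$ and $P(\Omega)=h|\Omega|$. If $|\Omega|<1/2$, then $\Omega$ is
a local minimizer of $P-h|\cdot|$, contrary to \eqref{eq:no-minimizer}. Hence
$|\Omega|=1/2$, and \eqref{eq:half} reads
$$
 h-1\geq e(1)\geq0.
$$
This proves that $h(M)\geq1$ in all cases, and that equality forces $e(1)=0$.

Assume now that $h(M)=1$. Lemma~\ref{lem:endpoint} gives a smooth function $f$
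with $\Delta f=-2f$ and $|\nabla f|^2=1-f^2$. In particular, $f\not\equiv0$, so
equality holds in \eqref{eq:gap} for the original metric. Under the holomorphic
sectional curvature assumption, \cite[Theorem~1.1]{FWY} shows that $M$, with that
metric, is $(\CP^1,\gFS)$.

Under the Ricci assumption, we use the notation of Lemma~\ref{lem:fields}. Since
$\int_M(\Delta f)^2=2\int_MG$, integrating the first identity in \eqref{eq:pm}
shows that $A$ commutes with $J$. Differentiating $G=1-f^2$ gives $AT=-fT$. Hence
$X_-=0$, and the second identity in \eqref{eq:pm} gives $|A|^2=2f^2$. On
$\{G>0\}$ we conclude that
$$
 A=-f\,\Pi,
$$
where $\Pi$ is the orthogonal projection onto the span of $\nu$ and $\xi$. Every
covariant derivative of $\nu$ is then a multiple of $\xi$, so $\Pi$ is parallel on
$\{G>0\}$. This set is dense, because $\Delta f=-2f\neq0$ on its complement. The
formula
$$
 \Pi=T\otimes T+JT\otimes JT-fA
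$$
extends $\Pi$ smoothly to $M$, as a parallel projection of rank two commuting
with $J$. The manifold $M$ is simply connected by Kobayashi~\cite{Kobayashi}. By
the de~Rham theorem, it is a K\"ahler product of a complex curve and a manifold
$N$. The function $f$ depends only on the first factor, on which
$\nabla^2f=-fg$. Obata's theorem shows that this factor is the unit sphere,
which is $(\CP^1,\gFS)$ in the original normalization.

We return to the original normalization to prove optimality. If $\CP^1$ has
constant curvature $K_1$, the product of a hemisphere with $N$ shows that
$$
 h(\CP^1\times N)\leq\sqrt{K_1}.
$$
Taking $K_1=2$ gives the converse statements in (1) and (2), and optimality under
$\Ric\geq2g$. For $n\geq2$ and $K_1>2$, let $N=\CP^{n-1}$ have constant
holomorphic sectional curvature $K_2$, where $K_1^{-1}+K_2^{-1}=1/2$; products of
this kind appear in \cite[Appendix~B]{CLZ}. Their holomorphic sectional
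curvatures are
$$
 K_1\tau^2+K_2(1-\tau)^2\geq2,\qquad0\leq\tau\leq1.
$$
Letting $K_1\to2$ proves optimality under $\HSC\geq2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
We use the normalization of this section, and we may assume that $\Sigma$ is
connected. Since $M$ is simply connected \cite{Tsukamoto,Kobayashi}, $\Sigma$
bounds a domain $\Omega$ with $|\Omega|\geq1/2$. By Lemma~\ref{lem:unstable},
$\Sigma$ is unstable. Push $\Sigma$ into $\Omega$ with speed given by the positive
first eigenfunction of the Jacobi operator. This gives domains
$\Omega_t\subset\Omega$ whose boundaries foliate a collar of $\Sigma$. Their
outward unit normals form a vector field $\nu$ with $\dv\nu>0$ for small $t>0$.

Let $\Omega'$ minimize perimeter among the subsets of $\Omega$ with volume at
least $1/2$. Suppose that $|\Omega'|>1/2$. For small $t$, the set
$\Omega'\cap\Omega_t$ is a competitor, and the divergence theorem gives
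$$
 P(\Omega'\cap\Omega_t)\leq P(\Omega')-\int_{\Omega'\setminus\Omega_t}\dv\nu.
$$
So $\Omega'\subset\Omega_t$ up to a null set. Then $\Omega'$ is a local minimizer
of perimeter, contrary to \eqref{eq:no-minimizer}. Thus $|\Omega'|=1/2$, and
\eqref{eq:half} gives $P(\Omega)\geq P(\Omega')\geq1/2$. Rescaling to the original
metric gives $\Area(\Sigma)\geq\Vol(M)/\sqrt2$.
\end{proof}

\end{document}
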